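\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\rd}{\mathrm d}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathbb G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\sM}{\mathsf M}
\newcommand{\sT}{\mathsf T}
\newcommand{\bw}{\mathbf w}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}

\begin{document}

\title[Monotone methods for Bellman equations]
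{Sharp error analysis of monotone methods on graded meshes for nondegenerate Bellman equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper determines, up to logarithmic factors, the convergence orders of monotone methods for uniformly parabolic Bellman equations in $\R^d$ with controlled drift and diffusion. We first establish a weighted regularity estimate of order four for the exact solution. Its weight blows up at $t=0$ and is otherwise governed by local averages of the residual of a single control, which a small corrector can cancel. For coefficients that are $C^{1,1}$ in space and Lipschitz in time, and for H\"older continuous initial data, we then bound the error of piecewise constant policies, of the Euler--Maruyama method and of finite difference methods by $CN^{-1}\log^2N$ on graded meshes with $N$ steps. In particular, monotone finite differences attain their formal order two in space up to logarithms, although the solution need not have three derivatives. Explicit examples show that the orders cannot be improved.
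\end{abstract}

\maketitle

\section{Introduction}

Bellman equations characterize the value functions of controlled diffusions. They also govern option prices under uncertain volatility and limit theorems under sublinear expectations; see e.g., \cite{KD,Peng}. We study the approximation of
\begin{equation}\label{eq.model}
\partial_tu=\sup_{\alpha\in\cA}\{L^\alpha u+f^\alpha\}\quad\text{in }(0,T]\times\R^d,\qquad u(0,\cdot)=u_0,
\end{equation}
where $\cA$ is a nonempty set and $L^\alpha u=a^\alpha(t,x):D^2u+b^\alpha(t,x)\cdot Du-c^\alpha(t,x)u$. Throughout, $k\in\{1,2\}$, $\gamma\in(0,2]$ and $\lambda,K>0$ are fixed, and the following conditions hold.
\begin{itemize}
\item[(A1)] For every $\alpha$, the matrix $a^\alpha$ is symmetric, $\lambda I\le a^\alpha\le\lambda^{-1}I$, $c^\alpha\ge0$, and the $\cC^k$ norms of $a^\alpha,b^\alpha,c^\alpha,f^\alpha$ are at most $K$.
\item[(A2)] For every $x_0$ there is an affine function $\ell_{x_0}$ with $|\ell_{x_0}(x_0)|+|D\ell_{x_0}|\le K$ and $|u_0(x)-\ell_{x_0}(x)|\le K|x-x_0|^\gamma$ on $\R^d$.
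\end{itemize}
Here $\cC^1$ means Lipschitz in $x$ and $\frac12$-H\"older in $t$, while $\cC^2$ means $C^{1,1}$ in $x$ and Lipschitz in $t$. Condition (A2) covers bounded Lipschitz data ($\gamma=1$) and bounded $C^{1,1}$ data ($\gamma=2$).

Monotone, stable and consistent methods converge to the solution of \eqref{eq.model} \cite{BS,KD}. Their order has been studied since Krylov's method of shaking the coefficients \cite{K00}. Let $\tau$ and $h$ be the steps in time and space. For piecewise constant policies, the bound $\tau^{1/6}$ of \cite{K99} was improved to $\tau^{1/4}$ in \cite{JPR}, whereas computations show order one \cite{RF}. For finite differences, the order in $h$ is $\frac15$ for general monotone methods \cite{BJ}, $\frac12$ for methods of a special structure \cite{K05}, and $1$ for constant coefficients and smoother data \cite{DK}. These results allow degenerate diffusion, but uniform ellipticity has so far added little. It gives $h^{2/3}$ for elliptic problems in smooth domains \cite{K14}, and a small unspecified order without convexity \cite{CS}. The obstacle is that the Evans--Krylov theory only provides $u\in C^{2+\kappa}$ with a small $\kappa>0$. The truncation error is then merely $O(h^\kappa)$, while the formal error $O(\tau+h^2)$ calls for four derivatives. Our aim is to close this gap for nondegenerate equations.

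Our treatment of the singularity at $t=0$ follows the analysis of stochastic Volterra equations by Dai, Hong and Sheng \cite{DHS}. They use a convolution structure to replace a low global H\"older exponent by a higher one carrying a singular weight, and then compensate for the weight by a graded mesh. For \eqref{eq.model} the weight must be singular at $t=0$ and also where the optimal control switches. We do not locate the latter set. We measure its effect through the residuals
\[
g^\alpha:=\cL^\alpha u-f^\alpha\ge0,\qquad \cL^\alpha:=\partial_t-L^\alpha,
\]
which satisfy $\inf_\alpha g^\alpha=0$. After a rescaling that removes the initial singularity, Theorem \ref{thm.reg} gives, around every point and for every single control $\alpha$,
\begin{equation}\label{eq.intro}
\inf_{P\text{ cubic}}\|u-P\|_{2+\kappa;2^{-J}}\le C2^{-kJ}\Big(J^k+\sum_{i=1}^J2^{ki}\av{g^\alpha}{2^{-i}}\Big).
\end{equation}
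Here $\av{\cdot}{\rho}$ is the mean over a parabolic cylinder of radius $\rho$. Averaging $u$ produces an approximate supersolution, which is the observation behind \cite{K00}. We retain the margin in that inequality, and it is precisely $\av{g^\alpha}{\rho}$. By \eqref{eq.intro}, a suitable combination of averages over all dyadic scales therefore absorbs its own truncation error. Its reflection across $u$ gives the bound in the opposite direction. No regularity of the numerical solution is needed.

The initial singularity is treated with the graded mesh
\begin{equation}\label{eq.mesh}
t_n:=T(n/N)^r,\qquad n=0,1,\ldots,N,\qquad r\ge1,
\end{equation}
which is classical for Volterra equations \cite{Brunner} and has been used for backward stochastic equations with irregular data \cite{GM}. Theorem \ref{thm.main} is a pointwise-in-time error estimate for all monotone one-step methods satisfying certain moment conditions. For $r>k/\gamma$ it yields the error $CN^{-k/2}\log^kN$. Its main consequences are these.
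\begin{itemize}
\item Up to logarithms, piecewise constant policies have order $\frac12$ for Lipschitz coefficients and order $1$ for $\cC^2$ coefficients (Corollary \ref{cor.pcp}). Both orders are optimal.
\item For $k=\gamma=2$, monotone finite differences have error $O(h^2|\log h|^3)$, for parabolic and for stationary equations (Corollary \ref{cor.fd}).
\item The nondegenerate central limit theorem of Peng holds with error $O(N^{-1/2}\log^2N)$ for bounded Lipschitz test functions, in every dimension (Corollary \ref{cor.clt}).
\end{itemize}
To our knowledge, these orders were not known for general equations with controlled diffusion without smoothness assumptions on $u$. We do not treat degenerate equations or boundary conditions, and we do not know whether the logarithms are necessary.

Section \ref{sec.reg} contains the regularity estimates, and section \ref{sec.num} the error analysis and its applications. The lower bounds are given in section \ref{sec.ex}.

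\textbf{Notations.} The constant $C$ may change from line to line and depends only on $d,\lambda,K,T,\gamma,r$. For $z=(t,x)$ put $|z|=\max\{|t|^{1/2},|x|\}$, and let $[\cdot]_{\kappa;Q}$ be the $\kappa$-H\"older seminorm on $Q$ for this distance. Set
\[
\|\phi\|_{\cC^1}=\sup|\phi|+[\phi]_1,\qquad
\|\phi\|_{\cC^2}=\|\phi\|_{\cC^1}+\|D\phi\|_{\cC^1}+\|\partial_t\phi\|_{L^\infty}.
\]
Let $Q_\rho=(-\rho^2,0]\times B_\rho$ and $\rho_i=2^{-i}$. The mean of $v$ over $z+Q_\rho$ is $\sM_\rho v(z)$, and $\av v\rho=\sM_\rho v(0)$. We use the scaled norms
\begin{align*}
\|v\|_{2;\rho}&=\sup_{Q_\rho}\big(\rho^{-2}|v|+\rho^{-1}|Dv|+|D^2v|+|\partial_tv|\big),\\
\|v\|_{2+\kappa;\rho}&=\|v\|_{2;\rho}+\rho^\kappa\big([D^2v]_{\kappa;Q_\rho}+[\partial_tv]_{\kappa;Q_\rho}\big).
\end{align*}
In degrees of polynomials and orders of derivatives, $t$ counts twice. Thus affine functions depend on $x$ only. The space of polynomials of degree at most three is $\cP$, and $|p|$ is the largest modulus of a coefficient of $p$. Finally, $\sT v$ is the Taylor polynomial of $v$ of degree two at the origin.

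\section{Regularity theory}\label{sec.reg}

The goal of this section is Theorem \ref{thm.reg}. We first recall the interior Schauder estimate for convex equations, which goes back to Evans, Krylov and Safonov.

\begin{theorem}[{\cite{K87,Saf,LW}, \cite[Chapter XIV]{Lieb}}]\label{thm.EK}
Let $F(z,\bw)$ be convex and $K$-Lipschitz in $\bw=(w_0,w_1,w_2)$, where $w_0\in\R$, $w_1\in\R^d$ and $w_2$ is a symmetric matrix. Assume that, for some $m\geq0$, all $z,z'\in Q_1$ and all $Y\ge0$,
\begin{gather*}
\lambda\operatorname{tr}Y\le F(z,w_0,w_1,w_2+Y)-F(z,\bw)\le\lambda^{-1}\operatorname{tr}Y,\\
|F(z,0)|\le m,\qquad |F(z,\bw)-F(z',\bw)|\le K|z-z'|(|\bw|+m).
\end{gather*}
There is $\kappa=\kappa(d,\lambda)\in(0,1)$ such that every bounded viscosity solution of $\partial_tv=F(z,v,Dv,D^2v)$ in $Q_1$ is classical and satisfies
\[
\|v\|_{2+\kappa;1/2}\le C(d,\lambda,K)\big(\av{|v|}1+m\big).
\]
\end{theorem}

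The estimate is usually written with $\sup|v|$ on the right. The form above follows by applying the local maximum principle \cite[Chapter VII]{Lieb} to $\pm v$. In particular, the unique bounded viscosity solution $u$ of \eqref{eq.model} is classical for $t>0$. We fix this $\kappa$ from now on.

We call a continuous function $v$ on $(-1,0]\times\R^d$ a \emph{normalized solution} if it solves in $Q_1$ an equation of the form \eqref{eq.model}, whose data satisfy (A1) on $Q_1$ with a constant $C$ in place of $K$, and if
\[
\|v\|_{2+\kappa;1}\le C,\qquad |v(t,x)|\le C(1+|x|^2).
\]
In statements about $v$, the symbols $\cL^\alpha,f^\alpha,g^\alpha$ refer to its own equation. The next proposition describes the initial singularity.

\begin{proposition}\label{prop.init}
For $x_0\in\R^d$ and $0<R\le\sqrt T$,
\begin{equation}\label{eq.init}
|u(t,x)-\ell_{x_0}(x)|\le CR^{\gamma-2}(R^2+t+|x-x_0|^2)\quad\text{on }[0,T]\times\R^d.
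\end{equation}
If $4R^2\le t_*\le\min\{2^{r+2}R^2,T\}$, then
\begin{equation}\label{eq.scale}
v(t,x):=R^{-\gamma}(u-\ell_{x_0})(t_*+R^2t,x_0+Rx)
\end{equation}
is a normalized solution. Its data are $a^\alpha$, $Rb^\alpha$, $R^2c^\alpha$ and $R^{2-\gamma}(f^\alpha-\cL^\alpha\ell_{x_0})$, evaluated at $(t_*+R^2t,x_0+Rx)$. In particular, $|Du|+|D^2u|\le Ct^{\gamma/2-1}$.
\end{proposition}

\begin{proof}
Put $y=x-x_0$ and $\Phi=e^{C_1t}(R^2+C_1t+|y|^2)$. For large $C_1$ we have $\cL^\alpha\Phi\ge1+|y|$ for all $\alpha$. Moreover,
\[
|\cL^\alpha\ell_{x_0}-f^\alpha|\le C(1+|y|),\qquad |y|^\gamma\le R^{\gamma-2}(R^2+|y|^2),\qquad R^{\gamma-2}\ge T^{\gamma/2-1}.
\]
For large $C_2$, the functions $\ell_{x_0}\pm C_2R^{\gamma-2}\Phi$ are thus a strict supersolution and a strict subsolution, and they enclose $u$ at $t=0$ and for large $|y|$. The maximum principle gives \eqref{eq.init}. It follows that $|v|\le C(1+|x|^2)$ for $-4<t\le0$. The rescaled data are bounded in $\cC^k(Q_2)$ because $R\le\sqrt T$ and $\gamma\le2$. Theorem \ref{thm.EK}, rescaled to $Q_2$, completes the proof.
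\end{proof}

Our regularity estimate reads as follows.

\begin{theorem}\label{thm.reg}
Let $v$ be a normalized solution, $\alpha\in\cA$ and $J\ge1$ an integer. Set
\[
G_i:=\av{g^\alpha}{\rho_i},\qquad \Sigma:=J^k+\sum_{i=1}^J\rho_i^{-k}G_i.
\]
Then there are $P_0=0,P_1,\ldots,P_J\in\cP$ such that
\begin{equation}\label{eq.reg1}
|P_i|\le C\Sigma,\qquad\|v-P_i\|_{2+\kappa;\rho_i}\le C\Sigma\rho_i^k\qquad\forall\,0\le i\le J.
\end{equation}
In addition,
\begin{equation}\label{eq.reg2}
\big|(\cL^\alpha\sM_{\rho_i}v)(0)-f^\alpha(0)-G_i\big|\le C\Sigma^{(k-1)/2}\rho_i^k\qquad\forall\,1\le i\le J.
\end{equation}
\end{theorem}

Two elementary facts will be used. Taylor's formula, with interpolation for the gradient, gives
\begin{equation}\label{eq.taylor}
\|w-\sT w\|_{2;\rho'}\le C(\rho'/\rho)^\kappa\|w\|_{2+\kappa;\rho}\qquad\forall\,0<\rho'\le\rho.
\end{equation}
Next, for $\phi\in\cC^k(Q_1)$ define the affine function $\hat\phi=\phi(0)$ if $k=1$, and $\hat\phi(x)=\phi(0)+D\phi(0)\cdot x$ if $k=2$. Then
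\begin{equation}\label{eq.hat}
\sup_{Q_\rho}|\phi-\hat\phi|+\rho[\phi-\hat\phi]_{1;Q_\rho}\le C\rho^k\|\phi\|_{\cC^k(Q_1)}\qquad\forall\,0<\rho\le1.
\end{equation}

It is well known that Theorem \ref{thm.EK} may be applied after subtracting a quadratic polynomial. The main step towards Theorem \ref{thm.reg} is that a cubic polynomial may be subtracted too. This creates almost affine source terms whose slopes can be large. However, these terms are bounded above, so a steep one is very negative and its control is inactive.

\begin{proposition}\label{prop.cubic}
Let $v$ be a normalized solution, $\alpha\in\cA$, $p\in\cP$ and $0<\rho\le1$. Then $\|v-p\|_{2+\kappa;\rho/4}\le Cm$, where
\[
m:=\rho^{-2}\av{|v-p|}\rho+\av{g^\alpha}\rho+\rho^k(1+|p|).
\]
\end{proposition}

\begin{proof}
Put $w=v-p$ and, for every $\beta\in\cA$,
\begin{equation}\label{eq.phi}
\phi^\beta:=f^\beta-\cL^\beta p=\cL^\beta w-g^\beta.
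\end{equation}
Let $\hat\cL^\beta$ be the operator with coefficients $\hat a^\beta,\hat b^\beta,\hat c^\beta$. Both $\|\phi^\beta\|_{\cC^k(Q_1)}$ and $\|w\|_{2;1}$ are at most $C(1+|p|)$. Hence \eqref{eq.hat} shows
\begin{equation}\label{eq.phi2}
\sup_{Q_\rho}|\phi^\beta-\hat\phi^\beta|+\rho[\phi^\beta-\hat\phi^\beta]_{1;Q_\rho}+\sup_{Q_\rho}|(\cL^\beta-\hat\cL^\beta)w|\le Cm.
\end{equation}

Let $|y|\le3\rho/4$. By translating and rescaling a fixed smooth function, choose $\zeta\ge0$ with integral one, compactly supported in $(-\rho^2,0)\times B_{\rho/4}(y)$ and even in $x-y$. Then $\int\zeta\hat\phi^\beta=\hat\phi^\beta(y)$. The coefficients of $\hat\cL^\beta$ are affine, so integration by parts gives $|\int\zeta\hat\cL^\beta w|\le C\rho^{-2}\av{|w|}\rho$. Testing \eqref{eq.phi} with $\zeta$ therefore yields
\[
\Big|\hat\phi^\beta(y)+\int\zeta g^\beta\Big|\le Cm.
\]
Since $0\le\int\zeta g^\beta\le C\av{g^\beta}\rho$, we obtain for $|y|\le3\rho/4$
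\begin{equation}\label{eq.phi3}
\hat\phi^\beta(y)\le Cm\quad\forall\,\beta\in\cA,\qquad\hat\phi^\alpha(y)\ge-Cm.
\end{equation}
For $|x|\le\rho/2$, moving from $x$ a distance $\rho/4$ in the direction of $D\hat\phi^\beta$ shows that $\frac\rho4|D\hat\phi^\beta|\le Cm-\hat\phi^\beta(x)$. Together with \eqref{eq.phi2} and \eqref{eq.phi3}, this gives
\begin{equation}\label{eq.phi4}
\Big|\sup_\beta\phi^\beta(z)\Big|\le Cm,\qquad\rho[\phi^\beta]_{1;Q_\rho}\le C\big(m+|\phi^\beta(z)|\big)\qquad\forall\,z\in Q_{\rho/2}.
\end{equation}

Let $\varrho=\rho/2$. The function $\varrho^{-2}w(\varrho^2t,\varrho x)$ solves in $Q_1$ the equation with nonlinearity
\[
F(z,\bw)=\sup_\beta\big\{a^\beta:w_2+\varrho b^\beta\cdot w_1-\varrho^2c^\beta w_0+\phi^\beta\big\}(\varrho^2t,\varrho x).
\]
By \eqref{eq.phi4}, $|F(z,0)|\le Cm$, and so $|F(z,\bw)|\le C(|\bw|+m)$. Suppose that $\beta$ attains the supremum at $(z,\bw)$ up to $\varepsilon\in(0,m)$. Then $|\phi^\beta(\varrho^2t,\varrho x)|\le C(|\bw|+m)$. Using the same $\beta$ at $z'$ and the second bound in \eqref{eq.phi4}, we get
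\[
F(z,\bw)-F(z',\bw)\le\varepsilon+C|z-z'|(|\bw|+m).
\]
Let $\varepsilon\to0$ and exchange $z$ and $z'$. Theorem \ref{thm.EK} now applies and gives the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.reg}]
Let $\cL^0$ be $\cL^\alpha$ with all its coefficients frozen at the origin, and define
\[
s_j:=\min_{\ell\text{ affine}}\av{|\cL^0v-\ell|}{\rho_j},\qquad\sigma:=1+\sum_{j=0}^J\rho_j^{-k}(s_j+G_j).
\]
By \eqref{eq.taylor}, $s_j\le C\rho_j^\kappa$, so $\sum_js_j\le C$. Consequently
\[
1+\sum_{j=0}^J\rho_j^{-1}s_j\le C\sigma^{1/k}.
\]
This is trivial for $k=1$ and is the Cauchy--Schwarz inequality for $k=2$.

Let $p_i$ be the polynomials that Lemma \ref{lem.lin} constructs by convolution with the fundamental solution of $\cL^0$. Put $P_i=0$ for $i\le2$ and $P_i=p_{i-3}$ for $3\le i\le J$. Since $(\rho_i/\rho_j)^2\le(\rho_i/\rho_j)^k$ for $j\le i$, that lemma gives, for $3\le i\le J$,
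\[
|P_i|\le C\sigma^{1/k},\qquad\rho_{i-2}^{-2}\av{|v-P_i|}{\rho_{i-2}}\le C\sigma\rho_i^k.
\]
Also $G_{i-2}\le\sigma\rho_{i-2}^k$. Proposition \ref{prop.cubic} with $\rho=\rho_{i-2}$ thus yields
\begin{equation}\label{eq.reg3}
\|v-P_i\|_{2+\kappa;\rho_i}\le C\sigma\rho_i^k.
\end{equation}
For $i\le2$ this holds as well, because $\sigma\ge1$.

It remains to bound $\sigma$. Let $q=\sT v$. By \eqref{eq.taylor}, $\|v-q\|_{2;\rho_i}\le C$. For $k=2$, the identity
\[
v-q=(v-P_i)-\sT(v-P_i)+(P_i-\sT P_i)
\]
also gives $\|v-q\|_{2;\rho_i}\le C(\sigma\rho_i^2+\sigma^{1/2}\rho_i)$. As $\min\{1,y^2+y\}\le2y$ for $y\ge0$, in both cases
\[
\|v-q\|_{2;\rho_i}\le C(\sigma^{1/2}\rho_i)^{k-1}.
\]
The function $\psi:=f^\alpha+(\cL^0-\cL^\alpha)q$ is bounded in $\cC^k(Q_1)$ and satisfies
\[
\psi(0)=f^\alpha(0),\qquad\cL^0v-g^\alpha-\psi=(\cL^0-\cL^\alpha)(v-q).
\]
The coefficients of $\cL^0-\cL^\alpha$ are $O(\rho_i)$ on $Q_{\rho_i}$. With \eqref{eq.hat} we conclude that
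\begin{equation}\label{eq.reg4}
|\cL^0v-g^\alpha-\hat\psi|\le C\sigma^{(k-1)/2}\rho_i^k\quad\text{on }Q_{\rho_i},\qquad0\le i\le J.
\end{equation}
Since $g^\alpha\ge0$, this implies $s_i\le G_i+C\sigma^{(k-1)/2}\rho_i^k$. Summing and using $G_0\le C$, we find
\[
\sigma\le2\sum_{i=1}^J\rho_i^{-k}G_i+CJ\sigma^{(k-1)/2}.
\]
Hence $\sigma\le C\Sigma$, by Young's inequality if $k=2$, and \eqref{eq.reg1} follows from \eqref{eq.reg3}. Finally, $(\cL^\alpha\sM_{\rho_i}v)(0)=\av{\cL^0v}{\rho_i}$ and $\av{\hat\psi}{\rho_i}=f^\alpha(0)$. Averaging \eqref{eq.reg4} therefore proves \eqref{eq.reg2}.
\end{proof}

\section{Numerical methods}\label{sec.num}

The steps $\tau_n:=t_n-t_{n-1}$ of the mesh \eqref{eq.mesh} are nondecreasing and satisfy
\begin{equation}\label{eq.steps}
t_n\le2^rt_\nu,\qquad\tau_n\le rt_n/n\le r2^rt_\nu/\nu\qquad\text{for }1\le\nu<n\le2\nu.
\end{equation}
Let $\G_n\subset\R^d$ be Borel sets, for instance lattices or $\R^d$ itself. For $n\ge1$, $x\in\G_n$ and $\alpha\in\cA$, a method provides a number $\bar f=\bar f^\alpha_{n,x}$ and two nonnegative measures, $\mu=\mu^\alpha_{n,x}$ on $\G_{n-1}-x$ and $\mu'=\mu'^{\,\alpha}_{n,x}$ on $\G_n-x$. They are its explicit and implicit parts. Writing $w_n=w(t_n,\cdot)$, define
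\[
\cD_n^\alpha w(x):=\frac1{\tau_n}\Big\{w_n(x)-\int w_{n-1}(x+y)\,\mu(\rd y)-\int\big(w_n(x+y)-w_n(x)\big)\,\mu'(\rd y)\Big\}.
\]
A numerical solution is a sequence of bounded Borel functions $U_n$ on $\G_n$ with
\begin{equation}\label{eq.scheme}
\cS_n[U](x):=\inf_{\alpha\in\cA}\big\{\cD_n^\alpha U(x)-\bar f^\alpha_{n,x}\big\}=0,\qquad U_0=u_0|_{\G_0}.
\end{equation}
We assume that $\sup_{\alpha,x}\mu'(\R^d)<\infty$ for each $n$. With $\bar\mu=\mu+\mu'$, $\tau=\tau_n$ and the data evaluated at $(t_n,x)$, we also assume $|\bar f-f^\alpha|\le K\tau^{k/2}$ and
\begin{equation}\label{eq.mom}
\begin{gathered}
\mu(\R^d)\le1,\qquad\Big|\int y\,\rd\mu\Big|\le K\tau,\qquad\int|y|^4\,\rd\bar\mu\le K\tau^2,\\
\begin{aligned}
|\mu(\R^d)-1+\tau c^\alpha|&+\Big|\int y\,\rd\bar\mu-\tau b^\alpha\Big|\\
&+\Big|\int y^{\otimes2}\,\rd\bar\mu-2\tau a^\alpha\Big|+\Big|\int y^{\otimes3}\,\rd\bar\mu\Big|\le K\tau^{1+k/2}.
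\end{aligned}
\end{gathered}
\end{equation}
A method with these properties is called \emph{admissible}. For $k=1$ the bound on the third moments follows from the other bounds. No continuity of the measures in $x$ is required.

We shall use the following standard inequality, proved in Appendix \ref{app.stab}.

\begin{lemma}[Stability inequality]\label{lem.stab}
Let $V,W$ be bounded and Borel, and let $\delta\ge0$. If $\cS_n[V]\le\cS_n[W]+\delta$ on $\G_n$, then
\[
\sup_{\G_n}(V_n-W_n)^+\le\sup_{\G_{n-1}}(V_{n-1}-W_{n-1})^++\tau_n\delta.
\]
\end{lemma}

\subsection{General monotone methods}

Set $e_n:=\sup_{\G_n}|u(t_n,\cdot)-U_n|$. Our main result is the following pointwise-in-time estimate.

\begin{theorem}\label{thm.main}
Assume \textup{(A1)} and \textup{(A2)}, and let $r\ge1$. For every admissible method and all $1\le n\le N$,
\[
e_n\le C\begin{cases}
N^{-r\gamma/2},&\text{if }r\gamma<k,\\
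N^{-k/2}\log^{k+1}(2n),&\text{if }r\gamma=k,\\
t_n^{(\gamma-k/r)/2}N^{-k/2}\log^k(2n),&\text{if }r\gamma>k.
\end{cases}
\]
\end{theorem}

Taking the maximum over $n$ gives uniform-in-time estimates.

\begin{corollary}\label{cor.main}
Under the assumptions of Theorem \ref{thm.main}, for $N\ge2$:
\begin{itemize}
\item[(1)] when $r=1$ and $\gamma<k$, $\ \max_ne_n\le CN^{-\gamma/2}$;
\item[(2)] when $r>k/\gamma$, $\ \max_ne_n\le CN^{-k/2}\log^kN$.
\end{itemize}
\end{corollary}

For Lipschitz initial data and $\cC^2$ coefficients, grading thus raises the order from $\frac12$ to $1$, up to logarithms.

The proof needs two lemmas on a normalized solution $v$. In both, $\alpha,J,\Sigma$ are as in Theorem \ref{thm.reg} and $0<\tau\le\rho_J^2$. The measures $\mu,\mu'$ satisfy \eqref{eq.mom} for the data of $v$ at the origin, with a constant $C$ in place of $K$, and
\[
\cD w:=\frac1\tau\Big\{w(0)-\int w(-\tau,y)\,\mu(\rd y)-\int\big(w(0,y)-w(0)\big)\,\mu'(\rd y)\Big\}.
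\]
Inserting the monomials in $x$ of degree at most three, as well as $t$ and $tx_j$, we get from \eqref{eq.mom}
\begin{equation}\label{eq.poly}
|\cD p-\cL^\alpha p(0)|\le C\tau^{k/2}|p|\qquad\forall\,p\in\cP.
\end{equation}

\begin{lemma}\label{lem.cons}
Let $w=\sM_{\rho_i}v$ with $1\le i\le J$, or let $w=v$ and $i=J$. Then
\[
|\cD w-\cL^\alpha w(0)|\le C\Sigma\rho_i^k(\sqrt\tau/\rho_i)^\kappa.
\]
\end{lemma}

\begin{proof}
We claim that, for $0\le j\le J$,
\begin{equation}\label{eq.growth}
|v-P_j|(z)\le C\Sigma\rho_j^{k-2}(\rho_j+|z|)^4\qquad\forall\,z\in(-1,0]\times\R^d.
\end{equation}
This is clear if $j=0$ or $z\in Q_{\rho_j}$. Otherwise let $j'<j$ be the largest index with $z\in Q_{\rho_{j'}}$, and take $j'=0$ if $z\notin Q_1$. Then $|z|\ge\rho_{j'+1}\ge\rho_j$. By \eqref{eq.reg1}, or by the growth bound on $v$ if $z\notin Q_1$,
\[
|v-P_{j'}|(z)\le C\Sigma|z|^{2+k}\le C\Sigma\rho_j^{k-2}|z|^4.
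\]
For $j'<l\le j$, the cubic $P_l-P_{l-1}$ is bounded by $C\Sigma\rho_l^{2+k}$ on $Q_{\rho_l}$. Hence
\[
|P_l-P_{l-1}|(z)\le C\Sigma\rho_l^{k-1}|z|^3\le C\Sigma\rho_j^{k-2}\rho_l|z|^3.
\]
Since $\sum_{l>j'}\rho_l\le2|z|$, the claim follows.

Put $p=\sM_{\rho_i}P_{i-1}$ if $w=\sM_{\rho_i}v$, and $p=P_{i-1}$ if $w=v$. Let $W=w-p$. As $Q_{\rho_i}+Q_{\rho_i}\subset Q_{\rho_{i-1}}$, \eqref{eq.reg1} gives $\|W\|_{2+\kappa;\rho_i}\le C\Sigma\rho_i^k$. We use \eqref{eq.taylor} inside $Q_{\rho_i}$. Outside it we use \eqref{eq.growth} and $|\sT W(z)|\le C\Sigma\rho_i^k|z|^2$. For $-\frac14\le t\le0$ this yields
\[
|W-\sT W|(z)\le C\Sigma\rho_i^k|z|^2\big\{(|z|/\rho_i)^\kappa+(|z|/\rho_i)^2\big\}.
\]
By \eqref{eq.mom} and H\"older's inequality, $\int|y|^s\,\rd\bar\mu\le C\tau^{s/2}$ for $2\le s\le4$. Therefore
\[
|\cD(W-\sT W)|\le C\Sigma\rho_i^k(\sqrt\tau/\rho_i)^\kappa,\qquad\cL^\alpha(W-\sT W)(0)=0.
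\]
The rest of $w$ is the cubic $p+\sT W$, whose coefficients are at most $C\Sigma$. By \eqref{eq.poly} it contributes at most $C\Sigma\tau^{k/2}=C\Sigma\rho_i^k(\sqrt\tau/\rho_i)^k$, which completes the proof.
\end{proof}

\begin{lemma}\label{lem.corr}
Let $\theta_i=\frac12(\rho_J/\rho_i)^k$ and
\[
v^\pm:=v\pm\sum_{i=1}^J\theta_i(\sM_{\rho_i}v-v).
\]
There is $\eta\in(0,1]$, with the same dependence as $C$, such that $\sqrt\tau\le\eta\rho_J$ implies
\[
\cD v^+-f^\alpha(0)\ge-C(J\rho_J)^k,\qquad\cD v^--f^\alpha(0)\le2g^\alpha(0)+C(J\rho_J)^k.
\]
\end{lemma}

\begin{proof}
Note that $\theta:=\sum_i\theta_i\le1$ and $\sum_i\theta_iG_i=\frac12\rho_J^k(\Sigma-J^k)$. By \eqref{eq.reg2},
\[
\cL^\alpha v^\pm(0)-f^\alpha(0)=(1\mp\theta)g^\alpha(0)\pm\tfrac12\rho_J^k(\Sigma-J^k)\pm\mathcal R,
\]
where, by Young's inequality,
\[
|\mathcal R|\le C\rho_J^kJ\Sigma^{(k-1)/2}\le\rho_J^k\big(\tfrac14\Sigma+CJ^k\big).
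\]
On the other hand, Lemma \ref{lem.cons} gives
\[
|\cD v^\pm-\cL^\alpha v^\pm(0)|\le C\Sigma\rho_J^k\sum_{i=1}^J(\sqrt\tau/\rho_i)^\kappa\le C\eta^\kappa\rho_J^k\Sigma.
\]
Choose $\eta$ so that the last constant satisfies $C\eta^\kappa\le\frac14$. The term $\pm\frac12\rho_J^k\Sigma$ then absorbs both errors containing $\Sigma$. Since $g^\alpha(0)\ge0$, the two inequalities follow.
\end{proof}

The point of Lemma \ref{lem.corr} is that $\Sigma$ has disappeared, while $v^\pm$ do not depend on $\alpha$.

\begin{proof}[Proof of Theorem \ref{thm.main}]
We claim that
\begin{equation}\label{eq.slab}
e_1\le Ct_1^{\gamma/2},\qquad e_n\le e_\nu+Ct_\nu^{\gamma/2}\nu^{-k/2}\log^k(2\nu)\quad\text{for }1\le\nu<n\le\min\{2\nu,N\}.
\end{equation}

\textbf{Small $\nu$.} Use \eqref{eq.init} with $x_0=x$ and $R=\sqrt{t_n}$ for the explicit part of $\cD_n^\alpha u(x)$. For the implicit part use Taylor's formula and $|Du|+|D^2u|\le Ct_n^{\gamma/2-1}$ at time $t_n$. With \eqref{eq.mom} we obtain $\tau_n|\cS_n[u]|\le Ct_n^{\gamma/2}$. Lemma \ref{lem.stab} then gives $e_n\le e_{n-1}+Ct_n^{\gamma/2}$. As $e_0=0$, this proves \eqref{eq.slab} for $\nu<\nu_0:=r2^{r+4}\eta^{-2}$.

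\textbf{Large $\nu$.} Let $\nu\ge\nu_0$ and $R=\frac12\sqrt{t_\nu}$. Let $J$ be the largest integer with $\eta^2\rho_J^2\ge r2^{r+2}/\nu$. Then
\[
1\le J\le C\log\nu,\qquad\nu^{-1/2}\le\rho_J\le C\nu^{-1/2}.
\]
For $t_\nu\le t\le\min\{2^rt_\nu,T\}$ define
\[
u^\pm:=u\pm\sum_{i=1}^J\theta_i(\sM_{R\rho_i}u-u).
\]
Averaging preserves affine functions, so the rescaling \eqref{eq.scale} around any point of this strip turns $u^\pm$ into $v^\pm$. Since $|\sM_\rho v(0)-v(0)|\le C\rho^2$,
\begin{equation}\label{eq.size}
|u^\pm-u|\le CR^\gamma\sum_{i=1}^J\theta_i\rho_i^2\le CR^\gamma J\rho_J^k.
\end{equation}

Fix $\nu<n\le\min\{2\nu,N\}$, $x\in\G_n$ and $\alpha\in\cA$, and rescale around $(t_n,x)$. The step becomes $\tau=\tau_n/R^2$, and $\sqrt\tau\le\eta\rho_J$ by \eqref{eq.steps}. The images of $\mu,\mu'$ under $y\mapsto y/R$ satisfy \eqref{eq.mom} for the rescaled data. Indeed, the error in the moment of order $j\le3$ becomes $KR^{2+k-j}\tau^{1+k/2}$, and $R\le\sqrt T$. Let $\tilde f^\alpha$ denote the rescaled source. Then
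\[
\cD_n^\alpha u^\pm(x)-\bar f=R^{\gamma-2}\big(\cD v^\pm-\tilde f^\alpha(0)\big)+\big\{\cD_n^\alpha\ell_x(x)-\bar f-(\cL^\alpha\ell_x-f^\alpha)(t_n,x)\big\}.
\]
By admissibility, the modulus of the term in braces is at most $C\tau_n^{k/2}\le CR^{\gamma-2}\rho_J^k$. We apply Lemma \ref{lem.corr} and take the infimum over $\alpha$. Because $\inf_\alpha g^\alpha(0)=0$, we arrive at
\[
\cS_n[u^+]\ge-\delta,\qquad\cS_n[u^-]\le\delta,\qquad\delta:=CR^{\gamma-2}(J\rho_J)^k.
\]
Apply Lemma \ref{lem.stab} to the pairs $(U,u^+)$ and $(u^-,U)$ at the levels $\nu+1,\ldots,n$. In view of \eqref{eq.size} and $t_n-t_\nu\le CR^2$, we get $e_n\le e_\nu+CR^\gamma(J\rho_J)^k$. This proves \eqref{eq.slab}.

Finally, using \eqref{eq.slab} with $\nu=1,2,4,\ldots$ gives
\[
e_n\le CN^{-r\gamma/2}\sum_{j\geq0:\,2^j\le n}2^{j(r\gamma-k)/2}(1+j)^k.
\]
The three cases of the theorem correspond to the sign of $r\gamma-k$.
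\end{proof}

\subsection{Piecewise constant policies}

Let $\G_n=\R^d$ and let $B$ be a Brownian motion. For $0\le s\le\tau_n$ consider
\[
\rd X_s=b^\alpha(t_n-s,X_s)\,\rd s+\sqrt{2a^\alpha(t_n-s,X_s)}\,\rd B_s,\qquad X_0=x,
\]
and $\Lambda_s=\exp(-\int_0^sc^\alpha(t_n-s',X_{s'})\,\rd s')$. The recursion
\begin{equation}\label{eq.pcp}
U_n(x)=\sup_{\alpha}\E\Big[\Lambda_{\tau_n}U_{n-1}(X_{\tau_n})+\int_0^{\tau_n}\Lambda_sf^\alpha(t_n-s,X_s)\,\rd s\Big]
\end{equation}
is the dynamic programming equation for controls that change only at mesh points. Time is reversed, so these points cluster near the horizon of the control problem. By induction each $U_n$ is lower semicontinuous, hence Borel.

\begin{corollary}\label{cor.pcp}
The method \eqref{eq.pcp} is admissible. In particular, its error is at most $CN^{-k/2}\log^kN$ when $r>k/\gamma$ and $N\geq2$.
\end{corollary}

\begin{proof}
Put $Y_s=X_s-x$, $\mu=\E[\Lambda_{\tau_n};Y_{\tau_n}\in\cdot\,]$ and $\mu'=0$, and let $\tau_n\bar f$ be the expected integral in \eqref{eq.pcp}. The coefficients are bounded, so
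\[
|\E Y_s|+|1-\Lambda_s|\le Cs,\qquad\E|Y_s|^j\le Cs^{j/2}\quad(1\le j\le5).
\]
Let $\psi=f^\alpha$, or $\psi=L^\alpha[p(\cdot-x)]$ with a spatial monomial $p$ of degree at most three. By (A1), there is a vector $\chi$ with $|\chi|\le C$ and
\[
|\psi(t_n-s,x+y)-\psi(t_n,x)-\chi\cdot y|\le C(\sqrt s+|y|)^k(1+|y|)^3.
\]
Hence $\E[\Lambda_s\psi(t_n-s,X_s)]=\psi(t_n,x)+O(s^{k/2})$. For $\psi=f^\alpha$ this is the condition on $\bar f$. It\^o's formula for $\Lambda_sp(Y_s)$ gives \eqref{eq.mom}.
\end{proof}

\subsection{Euler--Maruyama method}

Let $\xi^\alpha$ be centered random vectors with identity covariance and $\E|\xi^\alpha|^4\le K$. If $k=2$, assume also that their third moments vanish, as they do in the Gaussian case. With the data evaluated at $(t_n,x)$, the Euler--Maruyama method is
\begin{equation}\label{eq.em}
U_n(x)=\sup_\alpha\Big\{e^{-\tau_nc^\alpha}\,\E\,U_{n-1}\big(x+\tau_nb^\alpha+\sqrt{2\tau_na^\alpha}\,\xi^\alpha\big)+\tau_nf^\alpha\Big\}.
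\end{equation}
Expanding the moments of the increment gives \eqref{eq.mom}, so Theorem \ref{thm.main} applies.

A special case is Peng's central limit theorem \cite{Peng}. Let $X_1,X_2,\ldots$ be independent and identically distributed under a sublinear expectation $\hat\E$, with $\hat\E\phi(X_1)=\sup_\alpha\int\phi\,\rd\pi^\alpha$. Suppose that the probability measures $\pi^\alpha$ on $\R^d$ are centered, have uniformly bounded fourth moments, and have covariances $2a^\alpha\ge2\lambda I$. Let $u$ solve \eqref{eq.model} with $b^\alpha=0$ and $c^\alpha=f^\alpha=0$, so that $u(1,0)$ is the $G$-normal expectation of $u_0$.

\begin{corollary}\label{cor.clt}
For bounded Lipschitz $u_0$ and $N\ge2$,
\[
\Big|\hat\E\,u_0\Big(\frac{X_1+\cdots+X_N}{\sqrt N}\Big)-u(1,0)\Big|\le CN^{-1/2}\log^2N.
\]
If all third moments of every $\pi^\alpha$ vanish, the bound is $CN^{-1/2}$.
\end{corollary}

\begin{proof}
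By the definition of independence under $\hat\E$, the first term is $U_N(0)$ for \eqref{eq.em} with $T=r=1$. Apply Theorem \ref{thm.main} with $\gamma=1$, taking $k=1$ and $k=2$ respectively.
\end{proof}

The order $\frac12$ is already optimal for sums of independent signs. The earlier orders are $\frac16$, or $\frac14$ for vanishing third moments, without nondegeneracy \cite{HL,K20}, and half of an Evans--Krylov exponent with it \cite{Song}. Some of those results require fewer moments.

\subsection{Finite difference method}

By the lemma of Motzkin and Wasow \cite{MW}, there is a finite set $E\subset\Z^d$, depending only on $d$ and $\lambda$, such that every symmetric matrix with spectrum in $[\lambda/2,1/\lambda]$ is a nonnegative combination of the matrices $e\otimes e$, $e\in E$. Apply this to $a^\alpha-\frac\lambda2I$ and add the coordinate vectors $\mathbf e_j$ to $E$. Then $a^\alpha=\sum_ea_e^\alpha\,e\otimes e$ with $a_e^\alpha\ge0$ and $a^\alpha_{\mathbf e_j}\ge\lambda/2$. Define
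\begin{align*}
L_h^\alpha\phi(x)&:=\sum_{e\in E}a_e^\alpha\frac{\phi(x+he)-2\phi(x)+\phi(x-he)}{h^2}\\
&\quad+\sum_{j=1}^db_j^\alpha\frac{\phi(x+h\mathbf e_j)-\phi(x-h\mathbf e_j)}{2h}-c^\alpha\phi(x).
\end{align*}
Take lattices $\G_n=h_n\Z^d\subset\G_{n-1}$ with $h_n\le\lambda/K$ and $h_n^2\le C\tau_n$. For example, $h_n$ may be a power of two comparable to $\sqrt{\tau_n}$. With the data evaluated at $(t_n,x)$, consider
\begin{equation}\label{eq.fd}
\frac{U_n-U_{n-1}}{\tau_n}=\sup_\alpha\{L_{h_n}^\alpha U_{n'}+f^\alpha\}\quad\text{on }\G_n.
\end{equation}
The implicit method has $n'=n$. The explicit method has $n'=n-1$, and for it we require $\tau_n\le c_0h_n^2$ with a sufficiently small $c_0=c_0(d,\lambda,K)$.

\begin{corollary}\label{cor.fd}
Both methods \eqref{eq.fd} are admissible. Moreover, for small $h$:
\begin{itemize}
\item[(1)] when $\gamma=2$, $r=1$, $h_n=h$ and $\tau_n$ is comparable to $h^2$,
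\[
\max_ne_n\le Ch^k|\log h|^{2k-1};
\]
\item[(2)] when the data do not depend on $t$ and $c^\alpha\ge\lambda$, the bounded solutions of $\sup_\alpha\{L^\alpha u+f^\alpha\}=0$ on $\R^d$ and of $\sup_\alpha\{L_h^\alpha U+f^\alpha\}=0$ on $h\Z^d$ satisfy
\[
\sup_{h\Z^d}|u-U|\le Ch^k|\log h|^{2k-1}.
\]
\end{itemize}
\end{corollary}

\begin{proof}
For $h\le\lambda/K$ we can write $L_h^\alpha\phi(x)=\int(\phi(x+y)-\phi(x))\,\varpi(\rd y)-c^\alpha\phi(x)$ with a measure $\varpi\ge0$ of mass $O(h^{-2})$. Its first two moments are $b^\alpha$ and $2a^\alpha$, and its third and fourth moments are $O(h^2)$. For the explicit method take
\[
\mu=\tau_n\varpi+\big(1-\tau_nc^\alpha-\tau_n\varpi(\R^d)\big)\delta_0,\qquad\mu'=0,\qquad\bar f=f^\alpha.
\]
For the implicit method take $(\mu,\mu',\bar f)=(1+\tau_nc^\alpha)^{-1}(\delta_0,\tau_n\varpi,f^\alpha)$. The factor lies between two positive constants, so it does not affect the vanishing of the infimum in \eqref{eq.scheme}. In both cases \eqref{eq.mom} holds, and (1) follows from Theorem \ref{thm.main}.

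In (2), Theorem \ref{thm.EK} shows that $u_0:=u$ satisfies (A2) with $\gamma=2$. Let $T=r=1$ and $N=\lceil(c_0h^2)^{-1}\rceil$, and let $\mathcal T$ denote one explicit step. This map fixes $U$ and is a contraction with constant $1-\lambda/N$ in the supremum norm on $h\Z^d$. Thus
\[
\|U-u\|_\infty\le e^{-\lambda}\|U-u\|_\infty+\|\mathcal T^Nu-u\|_\infty,
\]
and the last term is bounded by (1).
\end{proof}

\begin{remark}
Grading also lowers the cost. Consider $1$-periodic data with $\gamma=1$, $k=2$ and $d\ge3$, and the explicit method with powers of two $h_n$ comparable to $\sqrt{\tau_n}$. For $1+\frac2d<r<2$ the error is $O(\varepsilon)$ with $\varepsilon=N^{-r/2}$, and the number of nodes is
\[
\sum_nh_n^{-d}\le CN^{rd/2}\sum_nn^{-(r-1)d/2}\le C\varepsilon^{-d}.
\]
This is the order of the number of values needed just to resolve Lipschitz initial data. The uniform mesh uses about $\varepsilon^{-d-2}$ nodes for the same bound.
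\end{remark}

\section{Illustrative examples}\label{sec.ex}

Two examples for the method \eqref{eq.pcp} show that the powers of $N$ in Theorem \ref{thm.main} are sharp. In both, $d=1$ and $b^\alpha=c^\alpha=0$.

\textbf{The order $k/2$.} Let $\cA=\{-1,1\}$, $a^\alpha=1$, $u_0=0$ and $f^\alpha=\alpha\omega^{-k}\sin\omega x$. Then (A1) holds uniformly in $\omega\ge1$. The exact and numerical solutions satisfy
\[
\partial_tu=\partial_x^2u+\omega^{-k}|\sin\omega x|,\qquad U_n=e^{\tau_n\partial_x^2}U_{n-1}+\omega^{-k}|\sin\omega x|\int_0^{\tau_n}e^{-\omega^2s}\,\rd s.
\]
Taking means over a period and using Jensen's inequality, we find on every mesh with $N$ steps
\[
e_N\ge\frac2{\pi\omega^k}\sum_{n=1}^N\int_0^{\tau_n}(1-e^{-\omega^2s})\,\rd s\ge\frac{2N}{\pi\omega^k}\int_0^{T/N}(1-e^{-\omega^2s})\,\rd s.
\]
The choice $\omega=1$ gives one problem with analytic data for which $e_N\ge C^{-1}N^{-1}$. For $k=1$, the choice $\omega=\sqrt N$ shows that the worst error under (A1) is at least $C^{-1}N^{-1/2}$.

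\textbf{The order $r\gamma/2$.} Let $\cA=\{1,2\}$, $a^\alpha=\alpha$, $f^\alpha=0$ and $u_0=t_1^{\gamma/2}\cos(x/\sqrt{t_1})$. Then (A2) holds uniformly in $N$. Let $\bar u$ be the solution with initial value $\cos x$. By scaling,
\[
e_1=t_1^{\gamma/2}\sup_x\big|\bar u(1,x)-\max\{e^{-1}\cos x,e^{-2}\cos x\}\big|.
\]
The supremum is positive, because $\bar u(1,\cdot)$ is differentiable and the maximum is not. The worst uniform-in-time error is therefore at least $C^{-1}N^{-r\gamma/2}$. Consequently, the order $k/2$ cannot be reached on this class with a grading exponent $r<k/\gamma$.

\appendix

\section{Proof of the stability inequality}\label{app.stab}

\begin{proof}[Proof of Lemma \ref{lem.stab}]
Put $Z=V-W$ and $M=\sup_{\alpha,x}\mu'(\R^d)$. Since $\cD_n^\alpha$ is linear,
\[
\inf_\alpha\cD_n^\alpha Z\le\cS_n[V]-\cS_n[W]\le\delta.
\]
Given $\varepsilon>0$, choose $x\in\G_n$ with $Z_n(x)\ge\sup Z_n-\varepsilon$. As $\mu(\R^d)\le1$, every $\alpha$ satisfies
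\[
\tau_n\cD_n^\alpha Z(x)\ge\sup Z_n-\sup Z_{n-1}^+-(1+M)\varepsilon.
\]
Take the infimum over $\alpha$ and let $\varepsilon\to0$.
\end{proof}

\section{An auxiliary lemma}

The following linear estimate is an $L^1$ version of the dyadic proof of the Schauder estimates in \cite{Caf,XJW}.

\begin{lemma}\label{lem.lin}
Let $v$, $\cL^0$ and $s_j$ be as in the proof of Theorem \ref{thm.reg}. For every $i\ge0$ there is $p_i\in\cP$ such that
\[
|p_i|\le C\Big(1+\sum_{j=0}^i\rho_j^{-1}s_j\Big),\qquad\av{|v-p_i|}{\rho_{i+1}}\le C\rho_i^4\Big(1+\sum_{j=0}^i\rho_j^{-2}s_j\Big).
\]
\end{lemma}

\begin{proof}
Let $\ell_j$ attain the minimum defining $s_j$. The fundamental solution $\Gamma\geq0$ of $\cL^0$ vanishes for $t<0$ and satisfies $\int\Gamma(t,x)\,\rd x\le1$. Define
\[
v_j:=v-\Gamma*\big((\cL^0v-\ell_j)\mathbf 1_{Q_{\rho_j}}\big).
\]
Then $\cL^0v_j=\ell_j$ in $Q_{\rho_j}$, and Fubini's theorem gives
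\begin{equation}\label{eq.vj}
\av{|v-v_j|}{\rho_j}\le\rho_j^2s_j.
\end{equation}
Suppose that $\cL^0w=\ell$ in $Q_\rho$, with $\ell$ affine and $\rho\le1$. The interior estimates for constant coefficients show that every derivative $\partial^lw$ of order $l\le4$ satisfies
\[
\sup_{Q_{\rho/2}}|\partial^lw|\le C\rho^{-l}\big(\av{|w|}\rho+\rho^2\av{|\ell|}\rho\big).
\]
We apply this to $v_0$ on $Q_1$ and to $v_j-v_{j-1}$ on $Q_{\rho_j}$. Using \eqref{eq.vj} and $\av{|\ell_j-\ell_{j-1}|}{\rho_j}\le C(s_j+s_{j-1})$, and summing over $j\le i$, we obtain
\[
\sup_{Q_{\rho_{i+1}}}|\partial^lv_i|\le C\Big(1+\sum_{j=0}^i\rho_j^{2-l}s_j\Big),\qquad0\le l\le4.
\]
Let $p_i$ be the Taylor polynomial of $v_i$ of degree three at the origin. The cases $l\le3$ bound $|p_i|$. The case $l=4$ covers $D^4v_i$, $\partial_tD^2v_i$ and $\partial_t^2v_i$, and so bounds $v_i-p_i$ on $Q_{\rho_{i+1}}$. Combining this with \eqref{eq.vj} proves the second estimate.
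\end{proof}

\end{document}
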